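\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\sur}[1]{\searrow_{#1}}

\title{Surgery paths and the word metric on $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

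\begin{abstract}
We show that word length in $\Out(F_n)$ is additive, up to a multiplicative constant, along every sphere surgery path, provided the path is cut into pieces that make definite progress in the free factor graph. This reduces the estimation of distances in $\Out(F_n)$ to the case of bounded progress, and is an analogue of the top level of the Masur--Minsky distance formula. The proof rests on an exact convexity property: for a natural finite generating set, surgery towards a point never increases the distance to that point.

As applications, we bound conjugators between fully irreducible elements linearly in their word lengths, with a constant controlled by the translation length, and we show that convex cocompact subgroups are strongly contracting in this Cayley graph. It follows that, for this generating set, $\Out(F_n)$ is growth tight and has purely exponential growth.
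\end{abstract}

\maketitle

\section{Introduction}

This paper gives a two-sided estimate for the word metric on $\Out(F_n)$. The paths that one knows how to write down in this group, by folding graphs or by surgering spheres, can be very far from geodesic. We show that surgery paths nevertheless measure distance correctly once they are sampled at the scale of the free factor graph.

In a mapping class group, word length is estimated by the Masur--Minsky sum of subsurface projections \cite{MM}, and much of the work on the geometry of $\Out(F_n)$ aims at an analogue. Our starting point is the paper of Chu--Domat--Gao--Prasanna--Wright \cite{CDGPW}, which builds a new analogue of subsurface projection in the form of a Lipschitz retraction, and asks for further retractions and for a bounded projection theorem. We use surgery to retract paths without lengthening them, and deduce a bounded projection theorem for the word metric itself. Throughout, $n\geq 3$.

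\subsection{Surgery does not increase distance}

A \emph{marked graph} is a vertex of the spine of Outer space. Equivalently, it is an isotopy class of sphere systems in $M_n=\#_n S^1\times S^2$ with simply connected complementary regions. Two marked graphs are \emph{compatible} if they have a common refinement. Let $\cK$ be the graph whose vertices are the marked graphs and whose edges join compatible ones, and let $d$ be its metric.

Fix a rose $o\in\cK$ and set
\[
S=\{\phi\in\Out(F_n) : \phi o \text{ is compatible with } o\}.
\]
This is a finite generating set. Its word length $|\phi|$ equals $d(o,\phi o)$, except that the finitely many non-trivial elements fixing $o$ have length $1$.

Given sphere systems $X$ and $Y$, one can use an innermost disk of $X$ to cut a sphere of $Y$ in two \cite{Hatcher}. Repeating this until no intersections remain gives a \emph{surgery sequence from $Y$ to $X$}. Many choices are involved, and all of them are allowed below. Read backwards, a surgery sequence is a sequence of folds. It may be much longer than $d(X,Y)$, but it never leaves the ball of that radius.

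\begin{theorem}\label{T:convex}
Let $X$ and $Y$ be marked graphs. Every term $U$ of a surgery sequence from $Y$ to $X$ satisfies $d(X,U)\leq d(X,Y)$.
\end{theorem}

\subsection{Word length along the free factor graph}

Let $\pi$ be the usual projection to the free factor graph $\cF$, and write $d_\cF(X,Y)$ for the distance between $\pi(X)$ and $\pi(Y)$. Our main result is the following.

\begin{theorem}\label{T:additive}
There is a constant $D=D(n)$ with the following property. Suppose that $U_0,\ldots,U_k$ occur in this order in a surgery sequence between two marked graphs, and that $d_\cF(U_{j-1},U_j)\geq D$ for all $j$. Then
\[
d(U_0,U_k)\;\leq\;\sum_{j=1}^k d(U_{j-1},U_j)\;\leq\; 13\, d(U_0,U_k).
\]
\end{theorem}

\begin{corollary}\label{C:formula}
Let $\phi\in\Out(F_n)$, and take any surgery sequence from $o$ to $\phi o$. Put $U_0=o$ and, for as long as possible, let $U_j$ be the first term after $U_{j-1}$ with $d_\cF(U_{j-1},U_j)\geq D$. If $U_k$ is the last term chosen, put $U_{k+1}=\phi o$. Then
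\[
d(o,\phi o)\;\leq\;\sum_{j=1}^{k+1} d(U_{j-1},U_j)\;\leq\; 27\, d(o,\phi o).
\]
\end{corollary}

Each summand in the corollary is the distance between two points that are uniformly close in $\cF$. No thickness or bounded combinatorics is assumed, and the individual summands can be arbitrarily large.

\begin{remark}
Qing--Rafi \cite{QR} showed that folding paths are not quasi-geodesics in general. For example, folding $c\mapsto c(ab^s)^t$ takes about $st$ steps, while a detour takes $2s+t$. This example takes place in a bounded part of $\cF$. Theorem \ref{T:additive} says that, along surgery sequences, shortcuts always do, up to a bounded factor.
\end{remark}

\subsection{From convexity to contraction}

Given a geodesic $\gamma$ in $\cF$ parametrized by arclength, let $\ell(Z)$ be the parameter of a point of $\gamma$ closest to $\pi(Z)$. We call $\ell(Z)$ the \emph{position} of $Z$. Theorem \ref{T:additive} and our applications are all deduced from the next statement.

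\begin{theorem}\label{T:contract}
There is a constant $D_0=D_0(n)$ with the following property. Let $U$ be a term of a surgery sequence from a marked graph $Y$ to a marked graph $X$, and measure position along a geodesic from $\pi(Y)$ to $\pi(X)$. If $A$ and $B$ are any marked graphs with
\[
\ell(B)+D_0\;\leq\;\ell(U)\;\leq\;\ell(A)-D_0,
\]
then $d(B,U)\leq 6\,d(A,B)$.
\end{theorem}

In particular, if $Z$ is at distance $R$ from the surgery sequence, then the open ball of radius $R/7$ about $Z$ has uniformly bounded projection to $\gamma$. Compare Behrstock's contraction theorem for mapping class groups \cite{Behrstock}.

Here is the idea of the proof. If $Y$ and $X$ were equal to $B$ and $A$, we could quote Theorem \ref{T:convex}. A surgery sequence forgets its starting point once it has made progress in $\cF$, and this allows us to replace $Y$ by a point near $B$. The target $X$ cannot be replaced in the same way. Instead we run a second sequence backwards, so that $X$ becomes a starting point and can be replaced by a point near $A$. An exchange lemma shows that the surgeries producing $U$ remain valid while the target moves along this second sequence.

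\subsection{Conjugators}

Masur--Minsky used their formula to bound conjugators between pseudo-Anosov mapping classes \cite[Section 7]{MM}. We obtain a counterpart. Let $\tau(\phi)$ be the stable translation length of $\phi$ on $\cF$, which is positive when $\phi$ is fully irreducible \cite{BFhyp}.

\begin{theorem}\label{T:conj}
There is a constant $C=C(n)$ such that, if $\phi$ and $\psi$ are conjugate fully irreducible elements, then $\psi=h^{-1}\phi h$ for some $h$ with
\[
|h|\leq C\Big(1+\frac1{\tau(\phi)}\Big)\big(|\phi|+|\psi|\big).
\]
\end{theorem}

\subsection{Strong contraction and growth}

A subset of a graph is \emph{strongly contracting} if the closest point projections to it of the balls disjoint from it have uniformly bounded diameter. A finitely generated subgroup of $\Out(F_n)$ is \emph{convex cocompact} if its orbit map to $\cF$ is a quasi-isometric embedding. Cyclic groups generated by fully irreducible elements are examples.

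\begin{theorem}\label{T:strong}
Every convex cocompact subgroup is strongly contracting in the Cayley graph $\Cay(\Out(F_n),S)$.
\end{theorem}

\begin{corollary}\label{C:growth}
Let $b(r)$ be the number of elements with $|\phi|\leq r$, and let $\omega=\lim \frac1r\log b(r)$.
\begin{enumerate}[(1)]
\item There is a constant $C$ with $C^{-1}e^{\omega r}\leq b(r)\leq Ce^{\omega r}$ for all $r\geq0$.
\item For every infinite normal subgroup $N$, the exponential growth rate of $\Out(F_n)/N$ with respect to the image of $S$ is strictly less than $\omega$.
\end{enumerate}
\end{corollary}

\begin{remark}
Algom-Kfir \cite{AK} proved that axes of fully irreducible elements are strongly contracting for the Lipschitz metric on Outer space, and deduced that they are Morse in Cayley graphs. Strong contraction is not a quasi-isometry invariant, so it does not pass to Cayley graphs in the same way. Indeed, Rafi--Verberne \cite{RV} found a Cayley graph of a mapping class group in which a pseudo-Anosov axis is not strongly contracting. The exactness of the inequality in Theorem \ref{T:convex} is essential here.
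\end{remark}

\subsection{Previous work on surgery and retractions}

Sphere surgery is due to Hatcher \cite{Hatcher}. The idea of carrying a surgery from one sphere system to its neighbors appears in work of Hatcher--Vogtmann \cite{HV} and Hilion--Horbez \cite{HH}, and is dual to the combing rectangles of Handel--Mosher \cite{HMhyp}. Our Lemma \ref{L:transport} is a version of it. Our exchange lemma is close in spirit to the proof by Clay--Qing--Rafi \cite{CQR} that forward and backward surgery paths fellow travel in the sphere graph. Lipschitz retractions of $\Out(F_n)$ were constructed in \cite{HMret,HaHe}. Subfactor projections give lower bounds for word length \cite{BFsub,Taylor}. What is new here is the control, from above, of distances in $\Out(F_n)$ between points of a surgery sequence.

\subsection{Final remarks}

Our results fall short of a full distance formula, because they do not estimate the summands in Corollary \ref{C:formula}. The twisting recorded by the retraction of \cite{CDGPW} is among the things those summands contain. We also do not settle the question of Qing--Rafi \cite{QR} of whether any two points are joined by a quasi-geodesic that projects to a quasi-geodesic in the free splitting graph. Finally, Theorem \ref{T:conj} is linear on any class of elements whose translation lengths are bounded below, but we do not prove such a lower bound.

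\section{Surgery}

\subsection{Background}

We describe sphere systems by the partitions they induce on $\partial F_n$, which avoids any discussion of isotopy.

A \emph{half-space} is a non-empty proper clopen subset $H\subset\partial F_n$. We write $\ov H$ for its complement, and call the pair $\{H,\ov H\}$ a \emph{sphere} with \emph{sides} $H$ and $\ov H$. Two half-spaces, or their spheres, \emph{cross} if each side of one meets each side of the other. Otherwise they are \emph{nested}: some side of one is contained in some side of the other.

A \emph{system} is a non-empty $F_n$-invariant collection of pairwise nested half-spaces that is closed under complementation and has finitely many orbits. Two systems are \emph{compatible} if their union is a system.

\begin{remark}\label{R:facts}
We use the following standard facts; see \cite{Hatcher,Guirardel,CQR}.
\begin{enumerate}[(1)]
\item Each edge of a free splitting determines a sphere. This identifies systems with free splittings of $F_n$, and with isotopy classes of sphere systems in $M_n$. Subsystems correspond to collapses.
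\item The group $F_n$ acts freely on the spheres of a system, and a given half-space crosses only finitely many of them. So for systems $X$ and $Y$, the number $i(X,Y)$ of orbits of crossing pairs of spheres is finite.
\item A non-trivial $g\in F_n$ is elliptic in a system if and only if none of its spheres separates the two fixed points of $g$. The marked graphs are the systems with no non-trivial elliptic element.
\item Every marked graph contains a rose. The group $\Out(F_n)$ acts transitively on roses with finite stabilizers, and a rose is compatible with only finitely many systems.
\end{enumerate}
\end{remark}

In a path in $\cK$, each vertex can be replaced by a rose that it contains. So the distance between two roses is realized by a path of roses. Together with (4), this justifies the description of $S$ and of $|\phi|$ in the introduction.

\begin{definition}
Let $X$ and $Y$ be systems. A \emph{wave at $Y$ towards $X$} is a crossing pair $(H,E)$, with $H\in Y$ and $E\in X$, such that every $H'\in Y$ with $H'\subsetneq H$ is contained in $E$ or in $\ov E$.

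The \emph{elementary surgery} along this wave removes from $Y$ the orbit of the sphere of $H$, and adds the orbits of the spheres of $H\cap E$ and $H\cap\ov E$. We write $Y\sur{X}U$ if $U$ is obtained from $Y$ by a finite, possibly empty, sequence of elementary surgeries towards $X$.
\end{definition}

The pairs $(H,E)$ and $(H,\ov E)$ define the same surgery, as do their translates. If $H\in Y$ crosses $E$ and $H'\subsetneq H$, then $\ov{H'}$ meets both sides of $E$. So $(H,E)$ is a wave exactly when $H$ is minimal among the half-spaces of $Y$ crossing $E$. In particular, waves exist unless $X$ and $Y$ are compatible. When the corresponding sphere systems are in normal form, waves are the innermost disks of $X$, and the operation above is the usual surgery \cite{Hatcher,CQR}. For completeness we check its basic properties.

\begin{lemma}\label{L:basic}
Let $Y'$ be obtained from $Y$ by an elementary surgery towards $X$.
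\begin{enumerate}[(a)]
\item $Y\cup Y'$ is a system.
\item $i(X,Y')<i(X,Y)$.
\item Every element that is elliptic in $Y'$ is elliptic in $Y$.
\item Every half-space of $Y$ that crosses nothing in $X$ belongs to $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(H,E)$ be the wave.

(a) The two new half-spaces $H\cap E$ and $H\cap\ov E$ are disjoint. A sphere of $Y$ either has a side containing $H$, or has a side properly contained in $H$ and hence contained in one of the new half-spaces. In both cases it is nested with them.

It remains to compare the new spheres with their translates by $g\neq1$. There is nothing to check if $H\cap gH=\emptyset$. If $gH\subsetneq H$, then $gH$ lies in one of the new half-spaces, and the case $H\subsetneq gH$ is symmetric. In the remaining case $g\ov H\subsetneq H$ and $\ov H\subsetneq gH$. Let $E_1$ be the side of $E$ disjoint from $g\ov H$, and let $E_2$ be the side of $gE$ disjoint from $\ov H$. Now $\ov H\subset\ov{E_2}$ meets both $E_1$ and $\ov{E_1}$, and $g\ov H\subset\ov{E_1}$ meets $E_2$. Since $E_1$ and $E_2$ are nested, they must be disjoint. Therefore $\ov H\cup E_1$ is disjoint from $g\ov H\cup E_2$. Each of the two new spheres has a side in the first set, and each of their $g$-translates has a side in the second.

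(b) The sphere of $E$ crosses $H$ but neither new half-space. Any other sphere of $X$ has a side $E'$ contained in a side of $E$, say $E'\subset E$. Then $E'$ does not cross $H\cap\ov E$. If it crosses $H\cap E$, then $E'$ meets both $H$ and $\ov H$. So does $\ov{E'}\supset\ov E$, and hence $E'$ crosses $H$.

(c) If $H$ contains exactly one of two given points, then so does one of $H\cap E$ and $H\cap\ov E$.

(d) Only translates of $H$ and $\ov H$ are removed.
\end{proof}

By (b), repeated surgery towards $X$ ends at a system compatible with $X$. The resulting list, starting with $Y$, is a \emph{surgery sequence from $Y$ to $X$}. By (a) and (c), if $Y$ is a marked graph then this list is a path in $\cK$.

\subsection{Carrying a surgery along a path}

\begin{lemma}\label{L:transport}
Suppose that $Y\sur{X}Y'$, and that $Z$ is a system compatible with $Y$. Then there is a system $Z'$ compatible with $Y'$ such that $Z\sur{X}Z'$.
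\end{lemma}

\begin{proof}
We prove two statements.
\begin{enumerate}[(i)]
\item If $Z\subset Y$, then $Z\sur{X}Z'$ for some $Z'\subset Y'$.
\item If $Z\supset Y$, then $Z\sur{X}Z'$ for some $Z'\supset Y'$.
\end{enumerate}
The lemma follows by applying (ii) to $Y\cup Z\supset Y$, and then (i) to $Z\subset Y\cup Z$. By induction, it is enough to prove (i) and (ii) when $Y'$ is obtained by a single surgery, along a wave $(H,E)$.

For (i), if $H\notin Z$ take $Z'=Z$. If $H\in Z$, then $(H,E)$ is also a wave at $Z$, and we let $Z'$ be the result of surgery along it.

For (ii), suppose that some half-space of $Z$ properly contained in $H$ crosses $E$, and let $H'$ be a minimal one. Then $(H',E)$ is a wave at $Z$. Since $(H,E)$ is a wave at $Y$, we have $H'\notin Y$. So surgery along $(H',E)$ replaces $Z$ by a system that still contains $Y$. By Lemma \ref{L:basic}(b), after finitely many such steps $(H,E)$ is a wave at the current system. Surgery along it gives a system containing $Y'$.
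\end{proof}

\begin{proof}[Proof of Theorem \ref{T:convex}]
Let $Y=Z_0,Z_1,\ldots,Z_L=X$ be a geodesic in $\cK$. Starting from $Z_0'=U$, Lemma \ref{L:transport} gives systems $Z_i'$ with $Z_i\sur{X}Z_i'$, each compatible with the previous one. They are marked graphs by Lemma \ref{L:basic}(c). There are no waves at $X$ towards $X$, so $Z_L'=X$. Hence $d(U,X)\leq L$.
\end{proof}

\begin{remark}
The same argument shows that the marked graphs compatible with a given free splitting $X$ span an isometrically embedded subgraph of $\cK$. Given a geodesic between two of them, surger one vertex until it is compatible with $X$, and carry the surgery along the path. Vertices already compatible with $X$ do not move, so we can repeat until all are. Compare \cite{HMret}.
\end{remark}

\subsection{The exchange lemma}

Next we let two systems move towards each other. The surgeries on one side remain valid until the two sides meet.

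\begin{lemma}\label{L:exchange}
Suppose that $B\sur{X}U$, and that $X'$ is obtained from $X$ by an elementary surgery towards $B$. If $U$ and $X'$ have no sphere in common, then $B\sur{X'}U$.
\end{lemma}

\begin{proof}
Let $X'$ be obtained along the wave $(E,K)$, where $E\in X$ and $K\in B$. The new half-spaces are
\[
P=E\cap K\qquad\text{and}\qquad Q=E\cap\ov K.
\]
Let $B=B_0,B_1,\ldots,B_m=U$ be a sequence of elementary surgeries towards $X$. By Lemma \ref{L:basic}(a), the half-spaces $P$ and $Q$ cross nothing in $X$. If one of them belonged to some $B_j$, it would belong to $U$ by Lemma \ref{L:basic}(d). So
\begin{equation}\label{E:absent}
P,Q\notin B_j\quad\text{for all } j.
\end{equation}

\textbf{Step 1: each $B_j$ contains a half-space $K_j$ with $K_j\cap E=P$.} Note that then $\ov{K_j}\cap E=Q$. Take $K_0=K$, and suppose $K_j$ is given. If $K_j\in B_{j+1}$ we keep it. Otherwise, after translating, $B_{j+1}$ is obtained along a wave $(H,E')$ with $H\in\{K_j,\ov{K_j}\}$. Thus $H\cap E$ is $P$ or $Q$. The half-spaces $E$ and $E'$ are nested, and there are three cases.

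If $E$ is a side of $E'$, then $H\cap E\in B_{j+1}$, contradicting \eqref{E:absent}.

If a side of $E'$ is properly contained in $E$, then it lies in $P$ or in $Q$, because $(E,K)$ is a wave. So it lies in a side of $K_j$, contradicting that $E'$ crosses $H$.

Therefore $E$ is contained in a side of $E'$, and we may assume $E\subset E'$. Then $H\cap E'\in B_{j+1}$ meets $E$ in $H\cap E$. So either it or its complement can serve as $K_{j+1}$.

\textbf{Step 2: the passage from $B_j$ to $B_{j+1}$ is an elementary surgery towards $X'$.} Let $(H,E')$ be its wave. If $E'\in X'$ there is nothing to prove. Otherwise, after translating and changing sides, $E'=E$.

Suppose that $K_j\subsetneq H$. Since $(H,E)$ is a wave and $K_j$ meets $E$, we get $K_j\subset E$. Then $K_j=P$, contradicting \eqref{E:absent}. In the same way $\ov{K_j}\subsetneq H$ is impossible. As $H$ and $K_j$ are nested, $H$ lies in a side of $K_j$. Exchanging the roles of $P$ and $Q$ if necessary, assume $H\subset K_j$. Then
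\[
H\cap P=H\cap E\qquad\text{and}\qquad H\cap\ov P=H\cap\ov E,
\]
and both sets are non-empty. The set $\ov H\cap\ov P$ contains $\ov H\cap\ov E$, so it is non-empty. So is $\ov H\cap P$, since otherwise $P=H\cap E\in B_{j+1}$. Thus $H$ crosses $P$. The displayed equalities now show that $(H,P)$ is a wave at $B_j$ towards $X'$, and that surgery along it gives $B_{j+1}$.
\end{proof}

\section{The contraction theorem}

In this section $O(1)$ denotes a quantity bounded in terms of $n$ alone.

\subsection{Hyperbolic background}

Let $\FS$ be the graph whose vertices are all systems and whose edges join compatible ones. It is quasi-isometric to the free splitting graph, and it contains $\cK$ as a subgraph. The map $\pi\colon\FS\to\cF$ sends a system to a vertex group of one of its one-edge collapses. We use the following results.

\begin{enumerate}[(F1)]
\item The graphs $\FS$ and $\cF$ are Gromov hyperbolic \cite{HMhyp,BFhyp}.
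\item The map $\pi$ is coarsely Lipschitz and coarsely equivariant. It sends each geodesic to a set at Hausdorff distance $O(1)$ from a geodesic with the corresponding endpoints \cite{KR}.
\item Surgery sequences are unparametrized quasi-geodesics in $\FS$, with constants depending only on $n$ \cite{HH}.
\end{enumerate}

If some $g\neq1$ is elliptic in both $Z$ and $Z'$, then $\pi(Z)$ and $\pi(Z')$ are both close to the smallest free factor containing $g$. So in this case $d_\cF(Z,Z')=O(1)$.

Let $\ell$ be the position function of a geodesic in $\cF$. The facts above, and the standard properties of closest point projection in a hyperbolic space, give the following.

\begin{enumerate}[(P1)]
\item We have $|\ell(Z)-\ell(Z')|\leq d_\cF(Z,Z')+O(1)$. In particular, $\ell$ is coarsely Lipschitz on $\FS$ and on $\cK$.
\item If $Z'$ lies between $Z$ and $Z''$ on a geodesic of $\FS$, or in a surgery sequence, then $\ell(Z')$ is within $O(1)$ of the interval with endpoints $\ell(Z)$ and $\ell(Z'')$.
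\item For each $t$ between $\ell(Y)$ and $\ell(X)$, every surgery sequence from $Y$ to $X$ has a term at position $t+O(1)$.
\end{enumerate}

\subsection{Changing the starting point}

The first lemma is where progress in the free factor graph is converted into closeness in $\cK$.

\begin{lemma}\label{L:start}
For every $k$ there is a constant $R=R(n,k)$ with the following property. Let $Y$ and $Y'$ be marked graphs at distance at most $k$ in $\FS$. If $Y\sur{X}U$ and $d_\cF(Y,U)\geq R$, then there is a marked graph $U'$ with $Y'\sur{X}U'$ and $d(U,U')\leq k$.
\end{lemma}

\begin{proof}
Let $Y=W_0,\ldots,W_m=Y'$ be a path in $\FS$ with $m\leq k$. Lemma \ref{L:transport} gives a path $U=W_0',\ldots,W_m'$ in $\FS$ with $W_i\sur{X}W_i'$ for all $i$.

Suppose that some $g\neq 1$ is elliptic in $W_i'$. By Lemma \ref{L:basic}(c) it is also elliptic in $W_i$, so $d_\cF(W_i,W_i')=O(1)$. Since $\pi$ is coarsely Lipschitz, this bounds $d_\cF(Y,U)$ in terms of $n$ and $k$. So if $R$ is large enough, every $W_i'$ is a marked graph. The new path then lies in $\cK$, and we take $U'=W_m'$.
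\end{proof}

The second lemma supplies pairs $Y,Y'$ to which the first can be applied.

\begin{lemma}\label{L:meet}
There is a constant $\kappa=\kappa(n)$ with the following property. Let $\sigma_1$ and $\sigma_2$ be surgery sequences, each running between a system at position at most $t-\kappa$ and a system at position at least $t+\kappa$, in either direction. Then there are terms $Z_1$ of $\sigma_1$ and $Z_2$ of $\sigma_2$ that are at distance $O(1)$ in $\FS$ and have position $t+O(1)$.
\end{lemma}

\begin{proof}
By (P3), choose a term $Z_1$ of $\sigma_1$ at position $t+O(1)$. Form a geodesic quadrilateral in $\FS$ with one side joining the ends of $\sigma_1$, one joining the ends of $\sigma_2$, one joining the two ends of low position, and one joining the two ends of high position. By (F3), the first two sides are at Hausdorff distance $O(1)$ from $\sigma_1$ and $\sigma_2$. So by hyperbolicity, $Z_1$ is within $O(1)$ of the second, third or fourth side.

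By (P2), positions on the third side are at most $t-\kappa+O(1)$, and those on the fourth are at least $t+\kappa-O(1)$. For large $\kappa$, (P1) excludes both. Hence $Z_1$ is within $O(1)$ of a term $Z_2$ of $\sigma_2$.
\end{proof}

\subsection{Proof of Theorem \ref{T:contract}}

Write $u=\ell(U)$ and $\Delta=d(A,B)$. The constants hidden in $O(1)$ do not depend on $D_0$, and we take $D_0$ large compared with all of them and with the constants in Lemmas \ref{L:start} and \ref{L:meet}. Since position is measured along a geodesic from $\pi(Y)$ to $\pi(X)$, we have
\[
\ell(Y)\leq\ell(B)\leq u-D_0\qquad\text{and}\qquad u+D_0\leq \ell(A)\leq\ell(X).
\]
Let $\sigma$ be the given surgery sequence from $Y$ to $X$, and let $\beta$ be any surgery sequence from $A$ to $B$. By Theorem \ref{T:convex},
\begin{equation}\label{E:beta}
\text{every term of $\beta$ is within distance $\Delta$ of $B$.}
\end{equation}

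\textbf{Step 1: replacing $Y$.} By Lemma \ref{L:meet}, there are terms $Y_1$ of $\sigma$ and $B_1$ of $\beta$ that are at distance $O(1)$ in $\FS$ and have position $u-D_0/2+O(1)$. By (P2), the term $Y_1$ comes before $U$ in $\sigma$, so $Y_1\sur{X}U$. By (P1), we have $d_\cF(Y_1,U)\geq D_0/2-O(1)$. So Lemma \ref{L:start} gives a marked graph $U_1$ with
\[
B_1\sur{X}U_1\qquad\text{and}\qquad d(U,U_1)=O(1).
\]

\textbf{Step 2: running backwards.} Let $\rho$ be a surgery sequence from $X$ to $B_1$. By Lemma \ref{L:meet}, there are terms $X_1$ of $\rho$ and $A_1$ of $\beta$ that are at distance $O(1)$ in $\FS$ and have position $u+D_0/2+O(1)$. By (P3), there is a term $X_2$ of $\rho$ at position $u+D_0/4+O(1)$. It comes after $X_1$ by (P2), so $X_1\sur{B_1}X_2$. Lemma \ref{L:start} now gives a marked graph $A_2$ with
\[
A_1\sur{B_1}A_2\qquad\text{and}\qquad d(X_2,A_2)=O(1).
\]
By Theorem \ref{T:convex} and \eqref{E:beta}, we have $d(B_1,A_2)\leq d(B_1,A_1)\leq 2\Delta$. Therefore
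\begin{equation}\label{E:X2}
d(B_1,X_2)\leq 2\Delta+O(1).
\end{equation}

\textbf{Step 3: replacing $X$.} By (P2), every term of $\rho$ up to and including $X_2$ has position at least $u+D_0/4-O(1)$. On the other hand $\ell(U_1)=u+O(1)$. Two systems with a common sphere are at distance at most $2$ in $\FS$, so none of these terms has a sphere in common with $U_1$. Applying Lemma \ref{L:exchange} to each step of $\rho$ from $X$ to $X_2$, we obtain
\[
B_1\sur{X_2}U_1.
\]
Theorem \ref{T:convex} then gives $d(X_2,U_1)\leq d(X_2,B_1)$.

Combining this with \eqref{E:beta} and \eqref{E:X2},
\[
d(B,U)\leq d(B,B_1)+d(B_1,X_2)+d(X_2,U_1)+d(U_1,U)\leq 5\Delta+O(1).
\]
Finally, $\ell(A)-\ell(B)\geq 2D_0$ and $\ell$ is coarsely Lipschitz on $\cK$. So for large $D_0$ the last error term is at most $\Delta$. \qed

\section{Applications}

\subsection{Additivity}

\begin{proof}[Proof of Theorem \ref{T:additive}]
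The first inequality is the triangle inequality. For the second, let the surgery sequence run from $Y$ to $X$, and measure position along a geodesic from $\pi(Y)$ to $\pi(X)$. Put $\ell_j=\ell(U_j)$. By (F2) and (F3), each $\pi(U_j)$ is within $O(1)$ of this geodesic. Together with (P2), this gives
\[
\ell_j-\ell_{j-1}\geq D-O(1).
\]
We take $D$ so large that these gaps exceed $2D_0$ by more than the amount that $\ell$ can change along one edge of $\cK$.

Let $U_0=Z_0,Z_1,\ldots,Z_L=U_k$ be a geodesic in $\cK$. For $0<j<k$, let $r_j$ be the first index with $\ell(Z_{r_j})\geq\ell_j+D_0$, and let $s_j$ be the last index before $r_j$ with $\ell(Z_{s_j})\leq\ell_j-D_0$. Our choice of $D$ gives $\ell(Z_{r_j})\leq\ell_{j+1}-D_0$. It follows that
\[
0\leq s_1<r_1\leq s_2<r_2\leq\cdots\leq s_{k-1}<r_{k-1}\leq L.
\]
Theorem \ref{T:contract}, with $B=Z_{s_j}$ and $A=Z_{r_j}$, gives $d(Z_{s_j},U_j)\leq 6(r_j-s_j)$. Setting $s_0=0$ and $s_k=L$, we conclude that
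\[
\sum_{j=1}^k d(U_{j-1},U_j)\leq\sum_{j=1}^k(s_j-s_{j-1})+2\sum_{j=1}^{k-1}6(r_j-s_j)\leq 13L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:formula}]
By Theorem \ref{T:convex}, the last summand $d(U_k,\phi o)$ is at most $d(o,\phi o)$. Hence $d(o,U_k)\leq 2d(o,\phi o)$, and by Theorem \ref{T:additive} the other summands add up to at most $26\,d(o,\phi o)$.
\end{proof}

\subsection{Conjugators}

\begin{proof}[Proof of Theorem \ref{T:conj}]
Write $\psi=g\phi g^{-1}$ and $\tau=\tau(\phi)$, and consider the two orbits
\[
Z_i=\phi^io\qquad\text{and}\qquad Z_i'=\phi^ig^{-1}o.
\]
They satisfy $d(Z_i,Z_{i+1})\leq|\phi|$ and $d(Z_i',Z'_{i+1})\leq|\psi|$. We will find a single marked graph close to both.

Take $m$ large. Let $\sigma$ be a surgery sequence from $Z_{-m}$ to $Z_m$, and measure position along a geodesic from $\pi(Z_{-m})$ to $\pi(Z_m)$. Its length $T$ satisfies $T/2m\to\tau$. There is a constant $c$, depending on $g$ but not on $m$, with $\ell(Z'_{-m})\leq c$ and $\ell(Z'_m)\geq T-c$. By (P3), there is a constant $D_1=D_1(n)>D_0$ such that, for each $t\in[0,T]$, some term of $\sigma$ has position within $D_1-D_0$ of $t$.

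Call $t$ a \emph{level} if it is a multiple of $2D_1$ lying in $[c+D_1,\,T-c-D_1]$. The number $M$ of levels satisfies $M/m\to\tau/D_1$. For each level $t$, let $r(t)$ be the first index in $[-m,m]$ with $\ell(Z_{r(t)})\geq t+D_1$. Let $s(t)$ be the last earlier index with $\ell(Z_{s(t)})\leq t-D_1$, and put $N(t)=r(t)-s(t)$. Define $r'(t)$, $s'(t)$ and $N'(t)$ in the same way from the second orbit.

If $s(t)<i<r(t)$, then $|\ell(Z_i)-t|<D_1$. For each $i$ this holds for at most one level. So $\sum_t(N(t)-1)\leq 2m$, and likewise for $N'$. For large $m$ there is therefore a level $t$ with
\[
N(t)+N'(t)\leq 2+\frac{4m}M\leq 3+\frac{4D_1}\tau.
\]
Let $U$ be a term of $\sigma$ with $|\ell(U)-t|\leq D_1-D_0$. Applying Theorem \ref{T:contract} to each orbit gives
\[
d(Z_{s(t)},U)\leq 6N(t)|\phi|\qquad\text{and}\qquad d(Z'_{s'(t)},U)\leq 6N'(t)|\psi|.
\]
The element $h=\phi^{s'(t)-s(t)}g^{-1}$ satisfies $h^{-1}\phi h=\psi$, and
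\[
d(o,ho)=d(Z_{s(t)},Z'_{s'(t)})\leq 6\Big(3+\frac{4D_1}{\tau}\Big)\big(|\phi|+|\psi|\big).
\]
Since $|h|\leq d(o,ho)+1$, the theorem follows.
\end{proof}

\subsection{Strong contraction and growth}

\begin{proof}[Proof of Theorem \ref{T:strong}]
Let $\Gamma$ be convex cocompact. In this proof, bounds may depend on $\Gamma$. Write $\dist(g,h)=|g^{-1}h|$, which is within $1$ of $d(go,ho)$.

The set $\pi(\Gamma o)$ is quasi-convex in $\cF$, and on $\Gamma o$ the metrics $d$ and $d_\cF$ are coarsely equivalent. For each $g\in\Out(F_n)$, choose $p(g)\in\Gamma$ minimizing $d_\cF(go,p(g)o)$. By hyperbolicity, $p$ is coarsely Lipschitz. It also moves the elements of $\Gamma$ a bounded amount. We claim that there is an integer $C$ such that
\begin{equation}\label{E:ball}
\dist(p(g),p(h))\geq C\quad\Longrightarrow\quad \dist(g,p(g))\leq\dist(g,h)+C.
\end{equation}

To see this, take a surgery sequence from $ho$ to $go$, and a geodesic from $\pi(ho)$ to $\pi(go)$. If $p(g)$ and $p(h)$ are far apart, this geodesic passes boundedly close to $\pi(p(h)o)$ and then to $\pi(p(g)o)$, and stays boundedly close to $\pi(\Gamma o)$ in between. Put $A=p(g)o$. If $p(g)$ and $p(h)$ are far enough apart, we can therefore choose $B\in\Gamma o$, with $d_\cF(A,B)$ bounded, and a term $U$ of the sequence such that
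\[
\ell(B)+D_0\leq\ell(U)\leq\ell(A)-D_0.
\]
Then $d(A,B)$ is bounded, so $d(A,U)$ is bounded by Theorem \ref{T:contract}. By Theorem \ref{T:convex} we have $d(go,U)\leq d(go,ho)$. This proves \eqref{E:ball}.

Now suppose that $\dist(g,h)\leq\dist(g,\Gamma)$. We show that $\dist(p(g),p(h))$ is bounded. This is clear if $\dist(g,h)\leq C+1$. Otherwise, let $h'$ lie on a geodesic from $g$ to $h$, at distance $C+1$ from $h$. Then
\[
\dist(g,h')+C<\dist(g,\Gamma)\leq\dist(g,p(g)),
\]
so \eqref{E:ball} gives $\dist(p(g),p(h'))<C$. Since $p$ is coarsely Lipschitz, $\dist(p(g),p(h))$ is bounded as well.

Thus $p$ sends every ball disjoint from $\Gamma$ to a set of uniformly bounded diameter. Taking $h$ to be a point of $\Gamma$ closest to $g$ shows in addition that $h$ is boundedly close to $p(g)$. So closest point projection to $\Gamma$ is at bounded distance from $p$, and the theorem follows.
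\end{proof}

\begin{proof}[Proof of Corollary \ref{C:growth}]
Suppose that a group that is not virtually cyclic acts properly and cocompactly on a geodesic metric space, and that it has an infinite cyclic subgroup whose orbit is quasi-isometrically embedded and strongly contracting. Then the action has purely exponential growth by Yang \cite{Yang}, and is growth tight by Arzhantseva--Cashen--Tao \cite{ACT}. For the action of $\Out(F_n)$ on $\Cay(\Out(F_n),S)$, these are statements (1) and (2). By Theorem \ref{T:strong}, any fully irreducible element generates a suitable cyclic subgroup.
\end{proof}

\end{document}
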